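\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}

\title{Total variation cutoff for Kac's random walk with nearest neighbor collisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Kac's random walk on $SO(n)$, with collisions allowed only between neighboring coordinates, has total variation cutoff at $\frac{2}{\pi^2}n^3\log n$ steps. This is the counterpart for the rotation group of Lacoin's theorem on adjacent transpositions. No monotonicity is used. The main tool is a new sharp entropy inequality on $SO(n)$, which we deduce from Busemann's intersection inequality. It controls all but the bottom of the spectrum, and the bottom is analyzed by comparison with independent particles.
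\end{abstract}

\section{Introduction}

In Kac's model of a gas \cite{Kac}, $n$ particles carry real velocities, and a collision rotates the velocities of two of them by a uniform angle. The velocity vector performs a random walk on a sphere. The product of all the rotations performs a random walk on $SO(n)$, which Hastings \cite{Hastings} proposed as a way of sampling orthogonal matrices. The basic question is how many collisions it takes to reach equilibrium.

The classical model has no geometry, since any two particles may collide. Here we place the particles on a line and let only neighbors collide. For $1\le k<n$ let $R_k(\theta)$ be the rotation by $\theta$ in the plane of $e_k,e_{k+1}$. Put $X_0=I$ and
\[
X_s=R_{k_s}(\theta_s)X_{s-1},
\]
where the $k_s\in\{1,\dots,n-1\}$ and $\theta_s\in[0,2\pi)$ are independent and uniform. The transition kernel is
\[
K=\frac1{n-1}\sum_{k=1}^{n-1}P_k,\qquad P_kf(x)=\frac1{2\pi}\int_0^{2\pi}f(R_k(\theta)x)\,d\theta .
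\]
Let $\mu_t$ be the law of $X_t$, let $U$ be Haar measure, and set
\[
d(t)=\|\mu_t-U\|_{\TV}=\sup_A|\mu_t(A)-U(A)|.
\]
By invariance, any other starting point gives the same distance.

Much is known when all pairs collide. The spectral gap was found in \cite{CCL,Maslen}. On the sphere, Jiang \cite{Jiang12} gave the first polynomial bound in total variation, Pillai and Smith \cite{PS17} found the order $n\log n$, and Jain and Mizgerd \cite{JM} proved cutoff from a coordinate vector. On $SO(n)$, the work of Diaconis and Saloff-Coste \cite{DSC} and Oliveira \cite{Oliveira} in weaker distances was followed by total variation bounds that are polynomial \cite{Jiang17}, then $O(n^2\log n)$ \cite{PS26}, and then $O(n^2)$ \cite{Jiang26}.

With local collisions, equilibrium has to be reached by diffusion, and sharp results have been confined to simpler state spaces. If the angles are restricted to multiples of $\pi/2$ and signs are ignored, our walk becomes the adjacent transposition shuffle. Wilson \cite{Wilson} located its mixing time within a factor of two, and Lacoin \cite{Lacoin} proved cutoff at $\pi^{-2}n^3\log n$. Caputo, Labb\'e and Lacoin \cite{CLL} did the same for the adjacent walk on the simplex. These proofs rest on a partial order preserved by the dynamics, and no such order is known on $SO(n)$. A unitary version of our walk describes networks of random beam splitters, for which convergence of moments at polynomial depth is shown in \cite{Shou}. We know of no earlier result that gives even the order of the total variation mixing time on the group. We determine it asymptotically.

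\begin{thm}\label{main}
Let $t_n=\frac{2}{\pi^2}n^3\log n$. There is an absolute constant $C$ such that, for every $a>0$,
\[
\liminf_{n\to\infty}d(\lfloor t_n-an^3\rfloor)\ge1-Ce^{-\pi^2a},\qquad
\lim_{n\to\infty}d(\lceil t_n+5n^3\log\log n\rceil)=0.
\]
In particular the walk has total variation cutoff at $t_n$.
\end{thm}

The order is replaced by an entropy inequality. For $f\ge0$ write
\[
\Ent f=\int f\log\frac{f}{\int f\,dU}\,dU,\qquad \Ent_kf=\int f\log\frac f{P_kf}\,dU .
\]

\begin{thm}\label{ent}
For every $n\ge2$ and every continuous $f\ge0$ on $SO(n)$,
\[
\Ent f\le\sum_{k=1}^{n-1}k(n-k)\Ent_kf .
\]
None of the coefficients can be decreased.
\end{thm}

\begin{remark}
1. The mixing time is twice that of the shuffle, although the slowest diffusive mode is the same. The statistic that detects this mode has fluctuations of relative size $1/n$ on $SO(n)$, against $1/\sqrt n$ for permutations.

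2. An inequality like Theorem \ref{ent} with all $\binom n2$ coordinate planes follows from \cite{BCLM}. That heat flow argument needs the generators to span the Lie algebra, whereas we have only $n-1$ of them. For other affine inequalities on flag manifolds, see \cite{DPP}.

3. The outer scheme of the upper bound is that of \cite{Jiang12}: run the walk, truncate the density, and finish in $L^2$. The spectral gap is not enough here, and we have to count eigenvalues. Lemma \ref{few} adapts the coupling of \cite{Oliveira}. Smoothing by differentiation in the angles also appears in \cite{PS26,Jiang26}. Lemma \ref{square} is a squaring argument in the manner of Knabe \cite{Knabe}. Claim \ref{c3} is a spin wave approximation (compare \cite{CGS}), and the lower bound follows Wilson's method.

4. We expect the true window to be of order $n^3$, but we do not remove the factor $\log\log n$. The two spectral estimates overlap only because $2-16/\pi^2<2/5$, and the proof as it stands does not extend to the cycle.
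\end{remark}

\section{Bounding the total variation distance}\label{s2}

In this section we deduce the upper bound in Theorem \ref{main} from Theorem \ref{ent} and three claims. Throughout, $n$ is large and $c,C$ are positive absolute constants. Put
\[
Q_k=1-P_k,\quad H=\sum_kQ_k,\quad\lambda=1-\cos\frac\pi n,\quad\beta=1-\frac\lambda{n-1},\quad w=n^3\log\log n .
\]
Thus $K=1-H/(n-1)$ and $0\le K\le1$. These operators make sense in every unitary representation of $SO(n)$. Note that $-\log\beta=\frac{\pi^2}{2n^3}(1+O(1/n))$. We need three preliminary facts.

\emph{Signs.} The group $\cS$ of diagonal matrices in $SO(n)$ is generated by the $R_k(\pi)$ and commutes with every $P_k$. On a subspace where $R_k(\pi)=-1$ we have $P_k=0$. Hence
\begin{equation}\label{signs}
H\ge1\ \text{ on the orthogonal complement of the $\cS$-invariant vectors.}
\end{equation}
A tensor of rank less than $n$ is $\cS$-invariant exactly when it is \emph{even}, meaning that each of its nonzero entries uses every index an even number of times.

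\emph{Blocks.} Apply Theorem \ref{ent} on $SO(b)$ to $1+\varepsilon g$ and let $\varepsilon\to0$. This gives $\operatorname{Var}g\le\frac{b^2}4\sum_k\|Q_kg\|_2^2$, and by Peter--Weyl the corresponding operator inequality holds in every representation. Let $\cB$ be a partition of $[n]=\{1,\dots,n\}$ into intervals of length at most $b$, and let $P_\cB$ be the projection onto the vectors fixed by $\prod_{B\in\cB}SO(B)$. The projections for different blocks commute, so
\begin{equation}\label{block}
1-P_\cB\le\tfrac14b^2H .
\end{equation}

\emph{Dimension.} Let $\mathcal W$ be a finite-dimensional space of functions that is invariant under right translations. The sum of the squares of an orthonormal basis is then constant, so
\begin{equation}\label{dim}
\dim\mathcal W=\sup_{0\ne\psi\in\mathcal W}\|\psi\|_\infty^2/\|\psi\|_2^2 .
\end{equation}

Let $m=n^{50}$ and let $\cP$ be the space of polynomials of degree at most $m$ in the matrix entries. Let $\kappa\in\cP$ be the probability density proportional to $(n+\tr x)^m$. It is a class function, so convolution with $\kappa$ commutes with $K$. By \eqref{dim} and $\|\kappa\|_2^2\le\|\kappa\|_\infty$,
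\begin{equation}\label{kappa}
\|\kappa\|_\infty\le\dim\cP\le(m+1)^{n^2}.
\end{equation}
From now on $t=\lceil t_n+5w\rceil$.

\begin{claim}\label{c1}
$\|\mu_t-\kappa*\mu_t\|_{\TV}\to0$.
\end{claim}

\begin{claim}\label{c2}
Let $N(E)$ be the number of eigenvalues of $H$ on $\cP$ that are at most $E$, counted with multiplicity. For $0\le E\le(\log n)^{-2}$,
\[
\log N(E)\le(0.4051\,n^2E+Cn^{0.38})\log n .
\]
\end{claim}

A tensor is \emph{traceless} if the contraction of any two of its slots vanishes.

\begin{claim}\label{c3}
Let $1\le r\le n^{0.39}$, and let $H$ act on the traceless tensors in $(\R^n)^{\otimes2r}$.

\emph{(a)} Every eigenvalue is at least $r\lambda'$, where $\lambda'=(1-n^{-c})\lambda$.

\emph{(b)} For $\lambda/2\le E<1$, at most $(2r-1)!!\,(CE/\lambda)^{r/2}$ eigenvalues are $\le E$.
\end{claim}

By Claim \ref{c1}, it is enough to show that $\kappa*\kappa*\mu_t$ is close to $U$. We begin with the truncation. By convexity and Theorem \ref{ent}, every continuous density $f$ satisfies
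\[
\Ent(Kf)\le\Ent f-\frac1{n-1}\sum_k\Ent_kf\le\Bigl(1-\frac4{n^3}\Bigr)\Ent f .
\]
Let $t_0=\lceil w\rceil$ and $f=K^{t_0}\kappa$, the density of $\kappa*\mu_{t_0}$. Then \eqref{kappa} gives $\Ent f\le Cn^2(\log n)^{-3}$. With $\Lambda=\exp(n^2/\log^2n)$ we get
\[
\int_{f>\Lambda}f\,dU\le\frac{1+\Ent f}{\log\Lambda}\to0 .
\]
So $\nu=\kappa*(f\one_{f\le\Lambda})$ is a nonnegative element of $\cP$ with $\int\nu=1-o(1)$ and $\|\nu\|_2^2\le\Lambda$. It remains to prove that
\begin{equation}\label{goal}
\Bigl\|K^{t-t_0}\nu-\int\nu\Bigr\|_2\to0 .
\end{equation}

Put $T=(t-t_0)/(n-1)$, $E_0=n^{-1.615}$ and $E_1=(\log n)^{-2}$. An eigenfunction of $H$ with eigenvalue $E$ is damped by a factor at most $e^{-TE}$, and $2T\ge\frac4{\pi^2}n^2\log n$. By \eqref{block}, the eigenvalue $0$ belongs only to the constants.

The eigenvalues above $E_1$ contribute at most $\Lambda e^{-2TE_1}=o(1)$ to the square of \eqref{goal}. For the others, let $A$ be $K^{t-t_0}$ times the spectral projection of $H$ on $\cP$ for $(0,E_1]$. Since $A$ commutes with right translations, its kernel satisfies $\|A(\cdot,y)\|_2=\|A\|_{\HS}$ for all $y$. Therefore
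\begin{equation}\label{trace}
\|A\nu\|_2^2\le\|A\|_{\HS}^2\le\sum_{0<E\le E_1}e^{-2TE},
\end{equation}
where the sum is over the eigenvalues of $H$ on $\cP$.

Group the eigenvalues in $(E_0,E_1]$ by the value of $j=\lceil n^2E\rceil\ge n^{0.385}$. By Claim \ref{c2} they contribute at most
\[
\sum_{j\ge n^{0.385}}n^{0.4052\,j}\,n^{-(4/\pi^2)(j-1)},
\]
which tends to $0$ because $4/\pi^2>0.40528$.

Finally, consider the eigenvalues in $(0,E_0]$. We use standard facts about representations of $SO(n)$; see \cite{GW}. Let $\sigma$ be an irreducible representation in $\cP$ in which such an eigenvalue occurs. Let $d_\sigma$ be its dimension, and let $|\sigma|$ be the sum of the absolute values of the coordinates of its highest weight. The eigenvalue has multiplicity at least $d_\sigma$ in $\cP$, so Claim \ref{c2} gives $\log d_\sigma\le n^{0.385}\log n$.

Suppose that $|\sigma|>2n^{0.39}$, and put $j=\lfloor n^{0.39}\rfloor$. Then the highest weight dominates $(1,\dots,1,0,\dots,0)$ with either $j$ or $j+1$ ones. This vector is therefore a weight of $\sigma$, and its Weyl orbit shows $d_\sigma\ge2^j$, a contradiction. Hence $|\sigma|\le2n^{0.39}$.

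So $\sigma$ is labeled by a partition of $|\sigma|$. It occurs in the traceless tensors of rank $|\sigma|$ with multiplicity $f_\sigma$, the number of standard tableaux of that shape. By \eqref{signs}, $|\sigma|=2r$ is even. Comparison with the $GL_n$ module of the same shape gives $d_\sigma\le f_\sigma(2n)^{2r}/(2r)!$. Consequently the representations with $|\sigma|=2r$ contribute at most $(2n)^{2r}/(2r)!$ times the corresponding sum over the traceless tensors of rank $2r$.

By Claim \ref{c3}, those tensors have no eigenvalue in $[j\lambda',(j+1)\lambda')$ when $j<r$. For $j\ge r$ they have at most
\[
(2r-1)!!\,(Cj)^{r/2}\le(2r-1)!!\,C^rr!\,e^j
\]
eigenvalues in that interval that are $\le E_0$. Since $t-t_0\ge t_n+3w$, we have $e^{-2T\lambda'}\le n^{-2}/\log n$. The remaining part of \eqref{trace} is therefore at most
\[
\sum_{r\ge1}\sum_{j\ge r}(Cn^2)^r\Bigl(\frac e{n^2\log n}\Bigr)^j\to0 .
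\]
This proves \eqref{goal} and the upper bound. The next four sections prove Theorem \ref{ent} and the claims, and Section \ref{lower} gives the lower bound.

\section{Proof of Theorem \ref{ent}}

Let $s\ge3$. For a continuous $g\ge0$ on $S^{s-1}$, let $\mathcal Rg(v)$ be the mean of $g$ over $S^{s-1}\cap v^\perp$. With norms taken for the uniform probability measure, Busemann's intersection inequality states that
\begin{equation}\label{bus}
\|\mathcal Rg\|_s\le\|g\|_{s/(s-1)} .
\end{equation}
For positive even $g$ this is the usual inequality for the star body with radial function $g^{1/(s-1)}$; see \cite{Busemann,Gardner}, and also \cite{Christ}. The general case follows by passing to the even part of $g$. The next lemma is the entropic dual of \eqref{bus}, in the sense of \cite{CC}.

\begin{lem}\label{pair}
Let $(u,v)$ be a random orthonormal pair in $\R^s$ with a positive continuous density. Let $L$, $R$ and $J$ be the relative entropies of $u$, $v$ and $(u,v)$ with respect to the uniform laws. Then $(s-1)(L+R)\le sJ$.
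\end{lem}

\begin{proof}
Let $f_1,f_2$ be the marginal densities and put $g_i=f_i^{(s-1)/s}$. By H\"older's inequality and \eqref{bus}, the mean of $g_1(u)g_2(v)$ under the uniform law is $\int g_2\,\mathcal Rg_1\le1$. The variational formula for entropy gives $J\ge\E\log(g_1(u)g_2(v))=\frac{s-1}s(L+R)$.
\end{proof}

We may assume that $f>0$. For $0\le a<b\le n$, let $f_{a,b}$ be the average of $f$ under left multiplication by the rotations of the coordinates $a+1,\dots,b$. Put $S(a,b)=\int f_{a,b}\log f_{a,b}\,dU$ and, for $b-a\ge2$,
\[
L(a,b)=S(a+1,b)-S(a,b),\qquad R(a,b)=S(a,b-1)-S(a,b).
\]
We show by induction on $s=b-a$ that
\begin{equation}\label{LR}
L(a,b)\le\sum_{a<k<b}(b-k)\Ent_kf,\qquad R(a,b)\le\sum_{a<k<b}(k-a)\Ent_kf .
\end{equation}
For $s=2$, both sides of each inequality equal $\Ent_{a+1}f$.

Let $s\ge3$. On each orbit of the subgroup just mentioned, $f/f_{a,b}$ is the density of a random element of $SO(s)$. Apply Lemma \ref{pair} to its first and last rows, multiply by $f_{a,b}$ and integrate. The result is
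\[
(s-1)\bigl(L(a,b)+R(a,b)\bigr)\le sJ,\qquad J=S(a+1,b-1)-S(a,b).
\]
Write $L'=L(a,b-1)$ and $R'=R(a+1,b)$. By definition $L(a,b)=J-R'$ and $R(a,b)=J-L'$. Hence $(s-2)J\le(s-1)(L'+R')$, and so
\[
(s-2)L(a,b)\le(s-1)L'+R',\qquad(s-2)R(a,b)\le L'+(s-1)R' .
\]
Now insert the induction hypothesis. In the first inequality, the coefficient of $\Ent_kf$ on the right is
\[
(s-1)(b-1-k)+(k-a-1)=(s-2)(b-k).
\]
The second inequality is symmetric, so \eqref{LR} follows. Finally,
\[
\Ent f=\sum_{a=0}^{n-2}L(a,n)\le\sum_kk(n-k)\Ent_kf .
\]

For sharpness, take $f=1+\varepsilon g$ with $g(x)=\sum_i(i-\frac{n+1}2)x_{i1}^2$. When $\sum a_i=0$, the variance of $\sum a_ix_{i1}^2$ is a fixed multiple of $\sum a_i^2$. In these units $\operatorname{Var}g=(n^3-n)/12$ and $\|Q_kg\|_2^2=1/2$ for every $k$. Since $\sum k(n-k)=(n^3-n)/6$, equality holds to order $\varepsilon^2$. \qed

\section{Proof of Claim \ref{c1}}

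Give $\mathfrak{so}(n)$ the inner product $\frac12\tr\xi^\top\zeta$. If $x_1,\dots,x_n$ are the rows of $X_s$, viewed as vectors, then the matrices
\[
v_{ij}(s)=x_ix_j^\top-x_jx_i^\top,\qquad i<j,
\]
form an orthonormal basis. A collision at $k$ fixes $v_{k,k+1}$. For each $j\ne k,k+1$ it rotates the pair $v_{kj},v_{k+1,j}$ by a uniform angle, and it fixes all the other basis vectors. With a suitable orientation of the angles,
\[
X_t^{-1}\frac{\partial X_t}{\partial\theta_s}=v_s,\qquad v_s:=v_{k_s,k_s+1}(s-1).
\]
We shall show that the operator $\Gamma=\sum_{s\le t}v_s\otimes v_s$ has a polynomially bounded inverse.

Let $\tau_k$ be the transposition $(k\ k{+}1)$. For a function $h$ of one site, or of an unordered pair of distinct sites, put $\cG h=\frac12\sum_k(h\circ\tau_k-h)$. On one site, the eigenvalues of $-\cG$ are $1-\cos(\pi a/n)$ for $0\le a<n$. Let $q(i)=(i-\frac{n+1}2)^2/n$. Direct computation gives, for $i<j$,
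\begin{equation}\label{gen}
\cG|i-j|=\one_{j=i+1}-\tfrac12(\one_{i=1}+\one_{j=n}),\qquad
\cG q(i)=\tfrac1n-\tfrac12(\one_{i=1}+\one_{i=n}).
\end{equation}
So the function $h(i,j)=|i-j|-q(i)-q(j)$ satisfies
\begin{equation}\label{poisson}
\cG h=\one_{|i-j|=1}-\tfrac2n,\qquad|h|\le n,\qquad|h\circ\tau_k-h|\le2 .
\end{equation}

\begin{lem}\label{few}
Let $t_1=\lceil t_n+3w\rceil$ and $\Gamma_1=\sum_{s\le t_1}v_s\otimes v_s$. Let $V$ be the spectral subspace of $\Gamma_1$ for $[0,\frac14)$. With probability $1-o(1)$, $\dim V\le n(\log n)^{-10}$.
\end{lem}

\begin{proof}
Let $M_s=(1-v_s\otimes v_s)\cdots(1-v_1\otimes v_1)$ and $z_s(i,j)=\E|M_s^\top v_{ij}(s)|^2$, so that $z_0=1$. A collision at $k$ erases the term $(k,k+1)$. In expectation it also replaces the terms $(k,j)$ and $(k+1,j)$ by their mean. Thus
\[
z_{s+1}=\Bigl(1-\frac{\mathcal L}{n-1}\Bigr)z_s,\qquad\mathcal L=-\cG+\one_{|i-j|=1}.
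\]
After antisymmetric extension, $-\mathcal L$ is the generator of two independent walks on the path. The eigenvalues of $\mathcal L$ are therefore sums of two distinct one-site eigenvalues, and lie in $[\lambda,4]$. With $M=M_{t_1}$ we get
\[
\E\|M\|_{\HS}^2\le n^2\beta^{t_1}\le n(\log n)^{-12}.
\]

For a unit vector $\xi$ we have $\xi-M\xi=\sum c_sv_s$, where $c_s=\langle M_{s-1}\xi,v_s\rangle$ and $\sum c_s^2=1-|M\xi|^2\le1$. If $|M\xi|\le\frac12$, then
\[
\tfrac12\le\langle\xi,\xi-M\xi\rangle\le\langle\xi,\Gamma_1\xi\rangle^{1/2}.
\]
The condition $|M\xi|\le\frac12|\xi|$ holds on a subspace of codimension at most $4\|M\|_{\HS}^2$. So $\dim V\le4\|M\|_{\HS}^2$, and Markov's inequality completes the proof.
\end{proof}

\begin{lem}\label{spread}
Let $p=\lceil\log n\rceil$ and $s\ge2n^3$. For all unit vectors $y,y'\in\R^n$, the $L^p$ norm of $\langle y',X_sy\rangle^2$ is at most $C(\log n)^3/n$.
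\end{lem}

\begin{proof}
Let $\ell=\lfloor n/\log^2n\rfloor$, and take a partition $\cB$ with block lengths in $[\ell,2\ell]$. Let $g$ be uniform on $\prod SO(B)$. Then $\langle y,gy\rangle$ is a convex combination of coordinates of uniform unit vectors in dimensions at least $\ell$. Hence
\[
\|P_\cB y^{\otimes2p}\|^2=\E\langle y,gy\rangle^{2p}\le\delta:=(2p/\ell)^p .
\]
The tensor $y_s=K^sy^{\otimes2p}$ is an average of tensors of this form. So \eqref{block} gives $\|y_s\|^2\le\delta+\ell^2\langle y_s,Hy_s\rangle$. Also $\|y_{s+1}\|^2\le\|y_s\|^2-\langle y_s,Hy_s\rangle/n$. It follows that
\[
\|y_s\|^2\le\delta+e^{-s/(n\ell^2)}\le2\delta\qquad(s\ge n^3).
\]
Define $y'_s$ in the same way from $y'$. For $s=s_1+s_2$ with $s_1,s_2\ge n^3$, we get $\E\langle y',X_sy\rangle^{2p}=\langle y'_{s_1},y_{s_2}\rangle\le2\delta$.
\end{proof}

\begin{lem}\label{gamma}
With probability $1-o(1)$, $\Gamma\ge n^{-5}$.
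\end{lem}

\begin{proof}
Condition on the first $t_1$ steps and on the event in Lemma \ref{few}. Let $\Pi$ be the projection onto $V$, and put $t_2=t_1+2n^3$ and $t_3=t_2+2n^3\le t$.

The weight of row $i$ in $V$ is
\[
\rho_i(s)=\sum_{j\ne i}|\Pi v_{ij}(s)|^2=\langle x_i,Sx_i\rangle,\qquad S=\sum_\xi\xi\xi^\top,
\]
where $\xi$ runs over an orthonormal basis of $V$. The matrix $S$ is positive semidefinite with trace $2\dim V$. Diagonalize it and use Lemma \ref{spread} and Minkowski's inequality. This gives $\|\rho_i(s)\|_p\le C(\log n)^{-7}$ for $s\ge t_2$. By Markov's inequality and a union bound, with probability $1-o(1)$,
\begin{equation}\label{rho}
\rho_i(s)\le(\log n)^{-6}\qquad\text{for all $i$ and all }t_2\le s\le t_3 .
\end{equation}

For $s\ge t_2$ consider
\[
\Psi_s=\sum_{t_2<u\le s}v_u\otimes v_u-\sum_{i<j}h(i,j)\,v_{ij}(s)\otimes v_{ij}(s).
\]
By \eqref{poisson}, the increment $\Delta_s=\Psi_{s+1}-\Psi_s$ has conditional mean $\frac2{n(n-1)}I$. Let $\Pi_k$ be the projection onto the span of those $v_{ij}(s)$ for which $\{i,j\}$ meets $\{k,k+1\}$. If the collision is at $k$, then $\Delta_s=\Pi_k\Delta_s\Pi_k$, and $\|\Delta_s\|\le2$ by \eqref{poisson}. Since $\|\Pi_k\Pi\Pi_k\|\le\rho_k+\rho_{k+1}$,
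\[
(\Pi\Delta_s\Pi)^2\le4(\rho_k+\rho_{k+1})\,\Pi\Pi_k\Pi .
\]
Moreover $\sum_k\Pi_k\le4$. So on the event \eqref{rho}, the martingale part of $\Pi\Psi_s\Pi$ has predictable quadratic variation of norm at most $\sigma^2=Cn^2(\log n)^{-6}$ at time $t_3$. Its increments have norm at most $3$.

By the matrix Freedman inequality \cite{Tropp}, the probability that this variation bound holds and the martingale has an eigenvalue below $-n$ is at most
\[
\dim V\cdot\exp\Bigl(-\frac{n^2/2}{\sigma^2+n}\Bigr)=o(1).
\]
The total drift is at least $4n$, and the second sum in $\Psi_s$ has norm at most $n$ at both ends. Thus, with probability $1-o(1)$, the operator $\Gamma_2=\sum_{t_2<u\le t_3}v_u\otimes v_u$ satisfies $\Pi\Gamma_2\Pi\ge n\Pi$.

Now let $\xi$ be a unit vector. If $|\xi-\Pi\xi|\ge n^{-2}$, then $\langle\xi,\Gamma_1\xi\rangle\ge n^{-4}/4$. Otherwise $\|\Gamma_2\|\le2n^3$ gives
\[
|\Gamma_2^{1/2}\xi|\ge\sqrt n\,|\Pi\xi|-\sqrt{2n^3}\,n^{-2}\ge1 .
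\]
Since $\Gamma\ge\Gamma_1+\Gamma_2$, the lemma follows.
\end{proof}

Fix $k_1,\dots,k_t$ and regard everything as a function of the angles. We have $|\partial_sv_u|\le2$, because this derivative is zero or a commutator of $v_s$ and $v_u$. Hence $\|\partial_s\Gamma\|\le4t$. Let $\chi$ be the piecewise linear function of the least eigenvalue of $\Gamma$ that equals $0$ below $n^{-5}/2$ and $1$ above $n^{-5}$.

For a smooth $F$ with $|F|\le1$ and $\xi\in\mathfrak{so}(n)$, write $\xi F(x)=\frac d{du}F(xe^{u\xi})|_{u=0}$. Where $\Gamma$ is invertible,
\[
(\xi F)(X_t)=\sum_s\langle v_s,\Gamma^{-1}\xi\rangle\,\partial_s[F(X_t)].
\]
Integration by parts on the torus of angles gives
\[
|\E\,\chi\,(\xi F)(X_t)|\le\E\sum_s\bigl|\partial_s(\chi\langle v_s,\Gamma^{-1}\xi\rangle)\bigr|\le Ct^2n^{10}|\xi|\le n^{19}|\xi| .
\]
Apply this to the translates $F(\cdot\,e^{u\xi})$ and integrate over $u\in[0,1]$. By Lemma \ref{gamma}, the laws of $X_t$ and $X_tg$ are at distance at most $Cn^{19}\|g-I\|_{\HS}+o(1)$, uniformly in $g$.

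Finally, $n+\tr g=2n(1-\|g-I\|_{\HS}^2/4n)$, so
\[
\kappa(g)\le\|\kappa\|_\infty\exp\bigl(-m\|g-I\|_{\HS}^2/4n\bigr).
\]
By \eqref{kappa}, $\kappa$ gives mass $1-o(1)$ to $\{\|g-I\|_{\HS}\le n^{-20}\}$. This proves the claim. \qed

\section{Proof of Claim \ref{c2}}

By \eqref{signs} we may restrict attention to $\cS$-invariant functions. For these, $\theta\mapsto\psi(R_k(\theta)x)$ has period $\pi$. Let $\Pi_{k,j}$ be the projection onto its frequencies $\pm2j$, so that $Q_k=\sum_{j\ge1}\Pi_{k,j}$.

The operator $H$ satisfies no logarithmic Sobolev inequality. We compare it with one that does:
\[
D=\sum_k\sum_{j\ge1}\gamma_j\Pi_{k,j},\qquad\gamma_j=1+\frac13+\dots+\frac1{2j-1}.
\]
Since $\sin^2(j\theta)/\sin\theta=\sum_{i<j}\sin(2i+1)\theta$, with $i$ starting from $0$, we have
\[
D\psi(x)=\frac14\sum_k\int_{-\pi/2}^{\pi/2}\bigl(\psi(x)-\psi(R_k(\theta)x)\bigr)\frac{d\theta}{|\sin\theta|}.
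\]
Thus $e^{-sD}$ is a symmetric Markov semigroup. It commutes with right translations and preserves $\cP$. The next lemma shows that $D$ and $H$ nearly agree at low energy.

\begin{lem}\label{square}
$\sum_k\sum_{j\ge2}\Pi_{k,j}\le8H^2$.
\end{lem}

\begin{proof}
Decompose under the copy of $SO(3)$ that acts on the coordinates $k,k+1,k+2$. In the representation of spin $J\ge1$, the projections $P_k$ and $P_{k+1}$ have rank one. The cosine $\alpha_J$ of the angle between their ranges is the absolute value at $0$ of the $J$th Legendre polynomial. This is $0$ for odd $J$ and $2^{-J}\binom J{J/2}$ for even $J$. So $\alpha_J\le\frac12$ for all $J\ge1$, and $\alpha_J\le\frac38$ for $J\ge3$.

In spin $J$ we have $Q_k+Q_{k+1}\ge1-\alpha_J$, whence
\[
Q_kQ_{k+1}+Q_{k+1}Q_k\ge-\alpha_J(Q_k+Q_{k+1}).
\]
In spin $0$ both sides vanish. Let $Z_k$ be the projection onto the spins $J\ge3$. The products $Q_kQ_l$ with $|k-l|\ge2$ are nonnegative, so
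\[
H^2\ge\sum_{k\le n-1}Q_k-\sum_{k\le n-2}\bigl(\tfrac12-\tfrac18Z_k\bigr)(Q_k+Q_{k+1})\ge\frac18\sum_{k\le n-2}Z_k(Q_k+Q_{k+1}).
\]
A frequency of at least $4$ occurs only in spins $J\ge4$. Hence $\sum_{j\ge2}\Pi_{k,j}$ is bounded by $Z_kQ_k$ if $k\le n-2$, and by $Z_{k-1}Q_k$ if $k=n-1$.
\end{proof}

On $\cP$ only frequencies up to $m$ occur, so $D\le H+C(\log n)H^2$ there. Let $E\le(\log n)^{-2}$ and $E'=(1+C/\log n)E$. By the min-max principle, $N(E)\le\dim\mathcal W$, where $\mathcal W$ is spanned by the $\cS$-invariant eigenfunctions of $D$ in $\cP$ with eigenvalue at most $E'$.

Beckner's inequality on the circle \cite{Beckner} states that
\[
\Ent(g^2)\le2\sum_{j\ge1}\gamma_j\|g_j\|_2^2,
\]
where $g_j$ is the component of $g$ with frequencies $\pm j$. Apply it on each orbit of $R_k$, in the variable $2\theta$. Together with Theorem \ref{ent} and $k(n-k)\le n^2/4$, it gives
\[
\Ent(\psi^2)\le\tfrac12n^2\langle\psi,D\psi\rangle .
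\]
By Gross's theorem for symmetric Markov semigroups \cite{Gross,Bakry}, this implies $\|e^{-sD}\psi\|_p\le\|\psi\|_2$ when $p-1=e^{8s/n^2}$. For $\psi\in\mathcal W$ we have $\|e^{sD}\psi\|_2\le e^{sE'}\|\psi\|_2$, and therefore
\[
\|\psi\|_p\le p^{\,n^2E'/8}\|\psi\|_2 .
\]

Take for $p$ an even integer in $[n^{1.62}/2,\,n^{1.62}]$. The polynomial $\psi^{p/2}$ has degree at most $mp/2$, so \eqref{dim} gives $\|\psi\|_\infty^p\le(mp)^{n^2}\|\psi\|_p^p$. Applying \eqref{dim} once more, now to $\mathcal W$,
\[
\log\dim\mathcal W\le\frac{2n^2}p\log(mp)+\frac{n^2E'}4\log p\le(Cn^{0.38}+0.405\,n^2E')\log n .
\]
The claim follows. \qed

\section{Proof of Claim \ref{c3}}

By \eqref{signs} we need only consider even tensors. Let $\omega$ be a perfect matching of the $2r$ slots, with its pairs listed in a fixed order, and let $x\in[n]^r$. Write $e_{\omega,x}$ for the basis tensor that has index $x_a$ in both slots of the $a$th pair. We think of the pairs as $r$ particles at the sites $x_1,\dots,x_r$. For a function $F(\omega,x)$ put
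\[
\Theta F=\sum_{\omega,x}F(\omega,x)\,e_{\omega,x}.
\]
Functions carry the $\ell^2$ norm for counting measure.

Given a partition $\cB$, call $F$ \emph{block-constant} if it depends on $x$ only through the blocks that contain the $x_a$. An even tensor fixed by $P_\cB$ is invariant under $\prod O(B)$. By the first fundamental theorem of invariant theory \cite{GW}, these tensors are exactly the $\Theta F$ with $F$ block-constant.

\emph{Proof of \textup{(b)}.} Take intervals of length at most $\lfloor E^{-1/2}\rfloor$, with $|\cB|\le1+2n\sqrt E\le C\sqrt{E/\lambda}$. By \eqref{block}, $P_\cB$ is injective on the spectral subspace for $[0,E]$. Its image there has dimension at most $(2r-1)!!\,|\cB|^r$.

\emph{Proof of \textup{(a)}.} Let $v$ be an even traceless unit tensor with $\langle v,Hv\rangle\le r\lambda$. Below, $\varepsilon$ stands for various quantities that are $O(n^{-c})$. Let $\ell=\lfloor n^{0.79}\rfloor$ and take $\cB$ with block lengths in $[\ell,2\ell]$. The exponents are chosen so that
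\[
\ell^2r\lambda=O(n^{-0.03}),\qquad r^2/\ell=O(n^{-0.01}).
\]
By \eqref{block}, $\|v-P_\cB v\|=\varepsilon$. Write $P_\cB v=\Theta F$ with $F$ block-constant.

We first check that $\Theta$ is almost an isometry on block-constant functions. An orthonormal basis of these functions is indexed by a matching together with a block for each pair. The images of two basis elements are orthogonal unless they assign the same block to every slot. In that case their inner product is $\prod_B|B|^{c_B-r_B}$. Here $r_B$ is the number of pairs in $B$, and $c_B$ is the number of cycles that the two matchings form there. The Gram matrix thus has unit diagonal, nonnegative entries, and row sums
\[
\prod_B\prod_{i=0}^{r_B-1}\Bigl(1+\frac{2i}{|B|}\Bigr)\le e^{r^2/\ell}.
\]
So it differs from the identity by $\varepsilon$ in operator norm. In particular $\|F\|=1+\varepsilon$.

Let $\E_a$ denote averaging over $x_a\in[n]$, and put $F_1=\prod_a(1-\E_a)F$ and $F_0=F-F_1$. These functions are block-constant and orthogonal to each other. The function $F_0$ is a sum of functions each independent of some $x_a$. Hence $\Theta F_0$ is a sum of tensors having a factor $\sum_ie_i\otimes e_i$. As $v$ is traceless,
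\[
0=\langle v,\Theta F_0\rangle=\langle\Theta F,\Theta F_0\rangle=\|F_0\|^2+\varepsilon .
\]

Let $\Omega$ be the set of $(\omega,x)$ in which the $x_a$ are distinct. The corresponding basis tensors are distinct, and the coefficient of $e_{\omega,x}$ in $\Theta F$ is $F(\omega,x)$. Define $g(\omega,x)=\langle v,e_{\omega,x}\rangle$ on $\Omega$. A block-constant function has at most a fraction $r^2/\ell$ of its squared norm outside $\Omega$. Therefore
\begin{equation}\label{close}
\|g-F_1\one_\Omega\|=\varepsilon,\qquad\|g\|=1+\varepsilon .
\end{equation}

On even tensors, $R_k(\pi/2)$ acts as the transposition $\tau_k$ of indices, so $Q_k\ge\frac12(1-\tau_k)$. Since $\tau_k$ preserves $\Omega$,
\begin{equation}\label{swap}
\langle v,Hv\rangle\ge\frac12\sum\bigl(g(\omega,x)-g(\omega,\tau_kx)\bigr)^2,
\end{equation}
where the sum is over the edges of the graph on $\Omega$ defined by the $\tau_k$.

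Fix a particle $a$. Deleting its site leaves the others at the distinct positions $y_b=x_b-\one_{x_b>x_a}$ in $[n-1]$. With $\omega$ and $y$ fixed, letting $x_a$ run from $1$ to $n$ traces a path in the graph. For each $a$ these paths partition $\Omega$. An edge that moves one particle lies on one path, and an edge that exchanges two particles lies on two. Give the edges of the second kind weight $\frac12$ on each of their paths. Every path then has $r-1$ weights equal to $\frac12$, and all its other weights equal $1$.

These weights hardly change the Poincar\'e constant. Let $\zeta_k\in\R^n$ be the indicator of $\{k+1,\dots,n\}$ minus its mean. Then $\varphi-\bar\varphi=\sum_k(\varphi_{k+1}-\varphi_k)\zeta_k$. So the best constant in
\[
\|\varphi-\bar\varphi\|^2\le C_*\cdot\tfrac12\sum_kw_k(\varphi_{k+1}-\varphi_k)^2
\]
is $C_*=\|\sum_k2w_k^{-1}\zeta_k\zeta_k^\top\|$. For unit weights it equals $1/\lambda$. Since $|\zeta_k|^2\le n/4$, for our weights it is at most $1/\lambda+rn/2=(1+\varepsilon)/\lambda$. If $A_a$ denotes averaging along the paths of particle $a$, then \eqref{swap} gives
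\begin{equation}\label{paths}
\langle v,Hv\rangle\ge(1+\varepsilon)\,\lambda\sum_{a=1}^r\bigl(\|g\|^2-\|A_ag\|^2\bigr).
\end{equation}

It remains to bound $A_ag$. Along a path we have $x_b\in\{y_b,y_b+1\}$ for $b\ne a$. If these two sites lie in a common block for every $b$, then the average of $F_1$ along the path is $\E_aF_1=0$. Each of the remaining paths consists of configurations in which some particle sits at an endpoint of a block. Such configurations carry at most a fraction $2r/\ell$ of $\|F_1\|^2$. Together with \eqref{close}, this shows that $\|A_ag\|=\varepsilon$ for every $a$. Now \eqref{paths} gives $\langle v,Hv\rangle\ge(1+\varepsilon)r\lambda$, which is (a). \qed

\section{The lower bound}\label{lower}

Let $\varphi_i=\sqrt{2/n}\,\cos(\pi(i-\frac12)/n)$. This is a unit vector with $\cG\varphi=-\lambda\varphi$. Put
\[
Y=X\operatorname{diag}(\varphi)X^\top,\qquad W=\sum_i\varphi_iY_{ii}.
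\]
Then $\sum_{i,j}Y_{ij}^2=1$, $W_0=1$ and $\E[W_{s+1}\mid X_s]=\beta W_s$. We show that $W$ has fluctuations of order at most $1/n$.

A collision at $k$ rotates the vector $(\frac12(Y_{kk}-Y_{k+1,k+1}),\,Y_{k,k+1})$ by a uniform angle. Let $\eta_k$ be the squared length of this vector. The entry $Y_{kk}$ changes by at most $2\sqrt{\eta_k}$, and $(\varphi_k-\varphi_{k+1})^2\le2\pi^2/n^3$. Hence
\begin{equation}\label{inc}
\E[(W_{s+1}-W_s)^2\mid X_s]\le Cn^{-4}\sum_k\eta_k .
\end{equation}

To bound the right side, consider
\[
G=2\sum_{i<j}(j-i)Y_{ij}^2-2\sum_iq(i)(Y^2)_{ii},\qquad|G|\le n .
\]
In expectation, a collision at $k$ replaces $Y_{k,k+1}^2$ by $\eta_k/2$. It averages $Y_{kj}^2$ with $Y_{k+1,j}^2$ for $j\ne k,k+1$, and it averages $(Y^2)_{kk}$ with $(Y^2)_{k+1,k+1}$. So \eqref{gen} gives
\[
(n-1)\,\E[G_{s+1}-G_s\mid X_s]=\sum_k\eta_k-\frac2n+Y_{11}^2+Y_{nn}^2\ge\sum_k\eta_k-\frac2n .
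\]
Over any $n^3$ consecutive steps, the expected values of $\sum_k\eta_k$ therefore add up to at most $4n^2$. By \eqref{inc}, the second moments of the martingale differences $W_{s+1}-\beta W_s$ add up to at most $C/n^2$ over such a period. Since $\beta^{n^3}\le1/e$, summing over the periods gives
\[
\E(W_s-\beta^sW_0)^2\le C/n^2\qquad\text{for all }s .
\]

This argument applies to any initial law. Starting from $U$ and letting $s\to\infty$, we obtain $\int W^2dU\le C/n^2$. Starting from the identity, at time $s=\lfloor t_n-an^3\rfloor$ we have
\[
\E W_s=\beta^s=(1+o(1))\,e^{\pi^2a/2}/n .
\]
Chebyshev's inequality, applied under $\mu_s$ and under $U$ to the event $\{W\ge\beta^s/2\}$, yields $d(s)\ge1-Ce^{-\pi^2a}$ for large $n$. This completes the proof of Theorem \ref{main}. \qed

\end{document}
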